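\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Kbb}{\mathbb{K}}
\newcommand{\Lbb}{\mathbb{L}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\pd}{pd}
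\DeclareMathOperator{\add}{add}
\numberwithin{equation}{section}

\begin{document}
\title{Which ring epimorphisms are universal localisations?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the universal localisations among the ring epimorphisms whose target is finitely presented, and among those whose target has projective dimension at most one. For finite dimensional algebras the answer is expressed through stability. We disprove a conjecture of Marks and \v{S}\v{t}ov\'{\i}\v{c}ek, and we show that the telescope conjecture fails for a finite dimensional algebra of global dimension two.
\end{abstract}
\maketitle

\section{Introduction}

A universal localisation in the sense of Cohn and Schofield (\cite{Co}, \cite{Sch}) is a ring epimorphism $f:A\ra B$ with $\Tor_1^A(B,B)=0$. The converse is false, as shown by Keller's example (\cite{Ke}) and by certain flat epimorphisms of commutative noetherian rings (\cite{AMSTV}). It does hold when $A$ is hereditary, by work of Krause and \v{S}\v{t}ov\'{\i}\v{c}ek (\cite{KS}). Marks and Vit\'oria proved it for an arbitrary ring $A$, provided that the left $A$-module $B$ is finitely presented \emph{and} of projective dimension at most one (\cite{MV}, Theorem A, found independently by Chen and Xi). For finite dimensional algebras $A$ and $B$, Marks and \v{S}\v{t}ov\'{\i}\v{c}ek proved it when the $B$-modules generate a functorially finite torsion class, and they conjectured that this assumption can be omitted (\cite{MS}, \S4).

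Our first theorem determines what happens under either one of the two hypotheses of Marks and Vit\'oria. Call $f$ \emph{rational} if $\coker(f)$ is a quotient of a direct sum of modules $\coker(\sigma)$, where each $\sigma$ is a map between finitely generated projective $A$-modules such that $B\otimes_A\sigma$ is invertible.

\medskip
\noindent\textbf{Theorem A} (Theorem \ref{Main}) \textit{Let $f:A\ra B$ be a ring epimorphism. Suppose that the left $A$-module $B$ is finitely presented \textbf{or} has projective dimension at most one. Then $f$ is a universal localisation if and only if $\Tor_1^A(B,B)=0$ and $f$ is rational.}
\medskip

When both hypotheses hold, the vanishing of $\Tor_1$ implies rationality, and one recovers the theorem of \cite{MV}. Over semiperfect or semihereditary rings, finite presentation can then be relaxed to finite generation (corollary \ref{fg}). For finite dimensional algebras, rationality can be replaced by a numerical condition and we obtain a complete answer.

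\medskip
\noindent\textbf{Theorem B} (Theorem \ref{stable}) \textit{A ring epimorphism $f:A\ra B$ of finite dimensional algebras over a field is a universal localisation if and only if $\Tor_1^A(B,B)=0$ and there is a weight $\theta$ for which every simple $B$-module is a $\theta$-stable $A$-module.}
\medskip

One would like to remove the rationality and stability conditions from these statements, at least for homological ring epimorphisms starting in a finite dimensional algebra. This is impossible. Over any field $\Kbb$ there is a gentle algebra $A$ of global dimension two with a homological ring epimorphism $A\ra M_6(\Kbb)$ that is not a universal localisation (example \ref{gentle}), so the conjecture in \cite{MS} is false. Projective dimension at most one does not suffice either, again over a finite dimensional algebra of global dimension two (example \ref{pdone}). By \cite{KS}, the global dimension in these examples is as small as possible.

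The statement even remains false if we allow localisation at perfect complexes of any length.

\medskip
\noindent\textbf{Theorem C} (Theorems \ref{nocompact} and \ref{telescope}) \textit{Over any field $\Kbb$ there are homological ring epimorphisms $f:A\ra B$ with
\begin{enumerate}
\item $\dim_\Kbb A=10$ and $B=M_7(\Kbb)$;
\item $\dim_\Kbb A=8$, $B=M_5(\Kbb\langle s,t\rangle)$ and $\pd_AB\leq1$,
\end{enumerate}
such that $B\otimes_A^\Lbb X\neq0$ for every non-zero perfect complex $X$. Moreover, the telescope conjecture fails for the derived category of some finite dimensional $\Kbb$-algebra of global dimension two.}
\medskip

The telescope conjecture holds for hereditary rings (\cite{KS}), while Keller's counterexample is not noetherian. Frolov has recently given a counterexample over a skew Laurent polynomial ring and announced one in a smooth and proper stable category (\cite{Fr}, Theorems 1.1 and 1.3). We know of no earlier counterexample among finite dimensional algebras.

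Section 2 collects the background, including a form of Cohn's Cramer rule, and gives a method for producing homological ring epimorphisms. Theorems A and B are proved in section 3, and theorem C in section 4. The examples in section 5 show that the conditions in theorems A and B are needed.

\section{Ring epimorphisms and localisations}

Rings have a unit and modules are left modules unless we say otherwise. We write $A\mbox{-}proj$ for the category of finitely generated projective $A$-modules, $\Dcal(A)$ for the unbounded derived category and $\rad(A)$ for the Jacobson radical. The letter $\Kbb$ denotes an arbitrary field and $D=\Hom_\Kbb(-,\Kbb)$. In a path algebra, $\beta\alpha$ means $\alpha$ followed by $\beta$. The simple, projective and injective modules at a vertex $i$ are $S_i$, $P_i$ and $I_i$.

\subsection{Universal localisations}
We use the following standard facts (\cite{GL}, \S4, and \cite{Sch}, Chapter 4). A ring epimorphism $f:A\ra B$ identifies the $B$-modules with a full subcategory $\Xcal_B$ of the $A$-modules, and $B\otimes_AM\cong M$ for $M$ in $\Xcal_B$. In particular, an $A$-submodule of a $B$-module is a $B$-submodule if and only if it lies in $\Xcal_B$. The epimorphism is \emph{homological} if $\Tor_i^A(B,B)=0$ for all $i>0$.

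For a set $\Sigma$ of maps in $A\mbox{-}proj$, the \emph{universal localisation} $A\ra A_\Sigma$ is the initial ring homomorphism that makes all maps of $\Sigma$ invertible. It is a ring epimorphism with $\Tor_1^A(A_\Sigma,A_\Sigma)=0$, and
\[\Xcal_{A_\Sigma}=\{M\mid \Hom_A(\sigma,M)\text{ is bijective for all }\sigma\in\Sigma\}.\]

\subsection{Rational ring epimorphisms}\label{rat}
Fix a ring epimorphism $f:A\ra B$. Let $\Sigma_f$ consist of all maps $\sigma$ in $A\mbox{-}proj$, up to isomorphism, for which $B\otimes_A\sigma$ is invertible. Equivalently, $\Hom_A(\sigma,M)$ is bijective for every $B$-module $M$. A block triangular map lies in $\Sigma_f$ whenever its diagonal blocks do. Put $R=A_{\Sigma_f}$ and factor $f$ as
\[A\xrightarrow{\ \iota\ }R\xrightarrow{\ h\ }B.\]
By the universal property, $f$ is a universal localisation if and only if $h$ is an isomorphism.

\begin{definition}
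We say that $f$ is \emph{rational} if $\coker(f)$ is a quotient of a direct sum of modules $\coker(\sigma)$ with $\sigma\in\Sigma_f$.
\end{definition}

The next two results are versions of Cohn's description of the rational closure and of his Cramer rule (\cite{Co}, Chapter 7; see also \cite{Sch}, Chapter 4). We include proofs of the exact statements that we need.

\begin{lemma}\label{cramer}
For every $r\in R$ there are $\sigma:P\ra Q$ in $\Sigma_f$ and an $A$-linear map $\phi:Q\ra R$ such that $\phi\sigma(P)\subseteq\iota(A)$ and $r\in\phi(Q)$.
\end{lemma}

\begin{proof}
Call a pair $(\sigma,\phi)$ admissible if $\sigma\in\Sigma_f$ and $\phi\sigma(P)\subseteq\iota(A)$. Finite direct sums of admissible pairs are admissible. Hence the images $\phi(Q)$ form a directed family, and their union is an $A$-submodule $R_0$ of $R$. The pair $(1_A,\iota)$ shows that $1\in R_0$. It therefore suffices to prove that $R_0$ lies in $\Xcal_R$.

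Let $\tau:P'\ra Q'$ be in $\Sigma_f$. The map $\Hom_A(\tau,R_0)$ is injective because $\Hom_A(\tau,R)$ is. Given $\beta:P'\ra R_0$, choose an admissible pair $(\sigma,\phi)$ with $\beta(P')\subseteq\phi(Q)$ and write $\beta=\phi\gamma$. Let $\psi:Q'\ra R$ satisfy $\psi\tau=\beta$. The map
\[P\oplus P'\longrightarrow Q\oplus Q',\qquad (p,p')\mapsto(\sigma(p)-\gamma(p'),\tau(p'))\]
lies in $\Sigma_f$, and its composite with $(\phi,\psi)$ sends $(p,p')$ to $\phi\sigma(p)$. We have found an admissible pair, so $\psi(Q')\subseteq R_0$. Thus $\Hom_A(\tau,R_0)$ is also surjective.
\end{proof}

\begin{proposition}\label{h}
With the notation above, the following hold.
\begin{enumerate}
\item $f$ is rational if and only if $h$ is surjective.
\item $\ker(h)\subseteq\rad(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $R\otimes_AB\cong B$, we may identify $R\otimes_Af$ with $h$, and so $\coker(h)\cong R\otimes_A\coker(f)$. This module vanishes if $f$ is rational. Conversely, if $b=h(r)$ and $(\sigma,\phi)$ is chosen for $r$ as in lemma \ref{cramer}, then $h\phi$ induces a map $\coker(\sigma)\ra\coker(f)$ whose image contains the class of $b$.

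(2) We must show that every $r\in R$ with $h(r)=1$ is a unit. Write $r=\phi(q)$ as in lemma \ref{cramer}, choose $\alpha:P\ra A$ with $\iota\alpha=\phi\sigma$, and define
\[\tau:P\oplus A\longrightarrow Q\oplus A,\qquad(p,a)\mapsto(\sigma(p)+aq,\alpha(p)).\]
For an $R$-module $M$, the map $\Hom_A(\tau,M)$ sends $(\psi,m)$ to $(\psi\sigma+\alpha(-)m,\ \psi(q))$. As $\Hom_A(\sigma,M)$ is bijective, we can substitute $\psi=\psi'-\phi(-)m$ to obtain the triangular map
\[(\psi',m)\mapsto(\psi'\sigma,\ \psi'(q)-rm)\]
and conclude that $\Hom_A(\tau,M)$ is bijective exactly when $r$ acts bijectively on $M$. This is the case for all $B$-modules, so $\tau\in\Sigma_f$. It is then also the case for $M=R$, and $r$ is a unit.
\end{proof}

\subsection{Constructing homological ring epimorphisms}
Let $A$ and $C$ be $\Kbb$-algebras and let $V$ be an $A$-$C$-bimodule that is free of rank $n\geq1$ over $C$. Put $V^*=\Hom_C(V,C)$ and $B=\End_C(V)\cong M_n(C)$. As a left $A$-module, $B\cong V^n$.

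\begin{lemma}\label{test}
The map $A\ra B$ is a homological ring epimorphism if and only if the evaluation $V^*\otimes_AV\ra C$ is bijective and $\Tor_i^A(V^*,V)=0$ for $i>0$. For $C=\Kbb$ this means that $\End_A(V)=\Kbb$ and $\Ext_A^i(V,V)=0$ for $i>0$.
\end{lemma}

\begin{proof}
We have $B\cong V\otimes_CV^*$, with both factors free over $C$. Hence
\[\Tor_i^A(B,B)\cong V\otimes_C\Tor_i^A(V^*,V)\otimes_CV^*,\]
and the multiplication $B\otimes_AB\ra B$ corresponds to evaluation. For $C=\Kbb$, use $D\Tor_i^A(DV,V)\cong\Ext_A^i(V,V)$.
\end{proof}

The following construction enlarges a given homological ring epimorphism by inserting a prescribed submodule $W$ into the modules over its target.

\begin{proposition}\label{construction}
Let $H$ be a finite dimensional $\Kbb$-algebra and $e$ an idempotent with $eH=\Kbb e$. Let $Y$ be an $H$-$C$-bimodule, free of finite rank over $C$, such that $eY\cong C$ and $H\ra\End_C(Y)$ is a homological ring epimorphism. Let $W$ be a finite dimensional $H$-module with $\Ext^i_H(Y,W)=0$ for all $i\geq0$. Form the trivial extension and the induced bimodule
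\[A=H\ltimes(W\otimes_\Kbb eH),\qquad V=A\otimes_HY.\]
Then $V\cong Y\oplus(W\otimes_\Kbb C)$ as an $H$-$C$-bimodule, the second summand is an $A$-submodule, and $A\ra\End_C(V)$ is a homological ring epimorphism. Moreover, $\pd_AV\leq\pd_HY$.
\end{proposition}

\begin{proof}
The description of $V$ follows from $eH\otimes_HY=eY\cong C$. As a right $H$-module, $A$ is the direct sum of $H$ and copies of $eH$, so it is projective. Hence $A\otimes_H-$ turns a projective resolution of $Y$ into one of $V$. This gives the bound on $\pd_AV$, as well as
\[\Tor_i^A(V^*,V)\cong\Tor_i^H(V^*,Y)\cong\Tor_i^H(Y^*,Y)\oplus\big(C\otimes_\Kbb\Tor_i^H(DW,Y)\big).\]
The last summand vanishes for all $i\geq0$, since $D\Tor_i^H(DW,Y)\cong\Ext_H^i(Y,W)$. In degree zero the isomorphism identifies the two evaluation maps. Now apply lemma \ref{test} to $Y$ and to $V$.
\end{proof}

\section{A necessary and sufficient condition for universal localisation}

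We keep the notation of subsection \ref{rat}. The first step requires no assumption on the size of $B$.

\begin{proposition}\label{idempotent}
Let $f:A\ra B$ be a rational ring epimorphism with $\Tor_1^A(B,B)=0$. Then $B\cong R/I$, where $I=\ker(h)$ is an idempotent ideal contained in $\rad(R)$. Furthermore, for every exact sequence of $A$-modules $0\ra\Omega\ra F\ra B\ra0$ with $F$ projective,
\begin{equation}\label{schanuel}
I\oplus(R\otimes_AF)\cong R\oplus(R\otimes_A\Omega).
\end{equation}
\end{proposition}

\begin{proof}
By proposition \ref{h}, $h$ is surjective and $I\subseteq\rad(R)$. The functor $R\otimes_A-$ fixes the exact sequence $0\ra I\ra R\ra B\ra0$, and $\Tor_1^A(R,R)=0$. The long exact sequence therefore gives $\Tor_1^A(R,B)=0$. Consequently,
\[0\longrightarrow R\otimes_A\Omega\longrightarrow R\otimes_AF\longrightarrow B\longrightarrow0\]
is an exact sequence of $R$-modules with projective middle term, and Schanuel's lemma yields (\ref{schanuel}). Applying $B\otimes_R-$ to the same sequence, we find
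\[I/I^2\cong\Tor_1^R(B,B)\cong\ker(B\otimes_A\Omega\ra B\otimes_AF)\cong\Tor_1^A(B,B)=0.\qedhere\]
\end{proof}

\begin{theorem}\label{Main}
Let $f:A\ra B$ be a ring epimorphism such that the left $A$-module $B$ is finitely presented or has projective dimension at most one. The following are equivalent.
\begin{enumerate}
\item $f$ is a universal localisation;
\item $f$ is rational and $\Tor_1^A(B,B)=0$.
\end{enumerate}
If these conditions hold and $B$ is finitely presented, then $f$ is the universal localisation at a single map.
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): Here $h$ is bijective, so $f$ is rational by proposition \ref{h}. The vanishing of $\Tor_1$ holds for every universal localisation.

(2) $\Rightarrow$ (1): By proposition \ref{idempotent}, $I=I^2\subseteq\rad(R)I$. If $B$ is finitely presented, we can take $F$ and $\Omega$ finitely generated. Then $I$ is finitely generated by (\ref{schanuel}), and $I=0$ by Nakayama's lemma. If $\pd_AB\leq1$, then $\Omega$ is projective, and so is $I$ by (\ref{schanuel}). A non-zero projective $R$-module $P$ satisfies $\rad(R)P\neq P$ (\cite{Ba}, Proposition 2.7), so again $I=0$. Thus $h$ is an isomorphism.

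For the last claim, $\coker(f)$ is finitely generated, and hence a quotient of $\coker(\sigma)$ for one $\sigma\in\Sigma_f$. As in the proof of proposition \ref{h}(1), the map $A_{\{\sigma\}}\ra B$ is surjective. Its kernel is a finitely generated left ideal, since $B\cong A_{\{\sigma\}}\otimes_AB$ is finitely presented over $A_{\{\sigma\}}$. Now $B\cong R$ is the direct limit of the localisations at the finite subsets of $\Sigma_f$. The generators of the kernel therefore vanish in $A_{\{\sigma\oplus\tau\}}$ for some $\tau\in\Sigma_f$. We obtain homomorphisms in both directions between $B$ and $A_{\{\sigma\oplus\tau\}}$ that are compatible with the epimorphisms from $A$. They must be mutually inverse.
\end{proof}

\begin{remark}\label{keller}
Some hypothesis on $B$ is unavoidable. Following Keller (\cite{Ke}), let $A$ be a valuation domain with a non-zero, countably generated, idempotent maximal ideal $\mathfrak m$. Then $A\ra A/\mathfrak m$ is homological and, being surjective, rational. It is not a universal localisation, since a matrix that is invertible modulo $\mathfrak m$ is invertible. The module $A/\mathfrak m$ is cyclic, of flat dimension one and of projective dimension two. So the hypotheses of theorem \ref{Main} cannot be weakened to any of these three properties. We do not give a criterion for arbitrary ring epimorphisms. By proposition \ref{idempotent}, what remains to be decided in general is whether an idempotent ideal inside $\rad(R)$ is zero.
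\end{remark}

The first case of the next result is Theorem A of \cite{MV}, and the map $g$ in the proof is the one used there.

\begin{corollary}\label{fg}
Let $f:A\ra B$ be a ring epimorphism such that $B$ is a finitely generated left $A$-module with $\pd_AB\leq1$. Assume that $B$ is finitely presented, or that every projective $A$-module is a direct sum of finitely generated ones, as happens when $A$ is semiperfect or left semihereditary. Then $f$ is homological if and only if it is a universal localisation.
\end{corollary}

\begin{proof}
Since $\pd_AB\leq 1$, the map $f$ is homological exactly when $\Tor_1^A(B,B)=0$. By theorem \ref{Main}, it suffices to show that this vanishing implies rationality. Take a projective resolution $0\ra P\ra A^n\ra B\ra0$. A lift of $f$ and the inclusion of $P$ define a map $g:A\oplus P\ra A^n$ with $\coker(g)\cong\coker(f)$. The resolution stays exact under $B\otimes_A-$ and $B\otimes_Af$ is invertible, so $B\otimes_Ag$ is invertible. In particular, $B\otimes_AP$ is finitely generated. Under either assumption we can therefore write $P=P'\oplus P''$ with $P'$ finitely generated and $B\otimes_AP''=0$. The restriction $\sigma$ of $g$ to $A\oplus P'$ lies in $\Sigma_f$, and $\coker(\sigma)$ maps onto $\coker(f)$.
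\end{proof}

For the rest of this section, $A$ is a finite dimensional $\Kbb$-algebra. A \emph{weight} is a homomorphism $\theta$ from the Grothendieck group of finite dimensional $A$-modules to $\mathbb Z$. Following King (\cite{Ki}), a module $M$ with $\theta(M)=0$ is \emph{$\theta$-semistable} if $\theta(U)\leq0$ for all submodules $U$. It is \emph{$\theta$-stable} if it is non-zero and $\theta(U)<0$ for all submodules $0\neq U\neq M$. A map $\sigma:P\ra Q$ in $A\mbox{-}proj$ has the weight
\[\theta_\sigma(M)=\dim\Hom_A(Q,M)-\dim\Hom_A(P,M).\]
If $\Hom_A(\sigma,M)$ is bijective and $U\subseteq M$, then $\Hom_A(\sigma,U)$ is injective. Thus
\begin{equation}\label{sub}
\theta_\sigma(U)\leq0,\quad\text{with equality if and only if }\Hom_A(\sigma,U)\text{ is bijective.}
\end{equation}

We need the following theorem on spaces of matrices.

\begin{theorem}[\cite{FR}; \cite{IQS}, \S\S1.2--1.3]\label{ncrank}
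Let $E$ and $E'$ be $\Kbb$-vector spaces of the same finite dimension and let $\Bcal\subseteq\Hom_\Kbb(E,E')$ be a subspace. Suppose that, for every subspace $U\subseteq E$, the span $\Bcal(U)$ of its images satisfies $\dim\Bcal(U)\geq\dim U$. Then $\Bcal\otimes_\Kbb M_d(\Kbb)$ contains an invertible map for some $d\geq1$.
\end{theorem}

The references assume that the field is large enough, but finite fields are covered as well. Over the algebraic closure, the function $\dim U-\dim\Bcal(U)$ is supermodular. It thus has a unique largest maximiser, which is Galois invariant, and so the hypothesis is preserved. We obtain an invertible map over a finite extension of $\Kbb$, and this extension embeds in a matrix ring over $\Kbb$.

Over an algebraically closed field, the next lemma is the familiar detection of semistability by determinantal semi-invariants (\cite{Ki}, \cite{DW}, \cite{SV}).

\begin{lemma}\label{det}
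If $M$ is $\theta$-semistable, then there is $\sigma$ in $A\mbox{-}proj$ such that $\Hom_A(\sigma,M)$ is bijective and $\theta_\sigma$ is a positive multiple of $\theta$.
\end{lemma}

\begin{proof}
After passing to a positive multiple, $\theta=\dim\Hom_A(Q,-)-\dim\Hom_A(P,-)$ for some $P$ and $Q$ in $A\mbox{-}proj$. The spaces $E=\Hom_A(Q,M)$ and $E'=\Hom_A(P,M)$ have the same dimension. Let $\Bcal$ consist of the maps $\Hom_A(\sigma,M)$ for $\sigma:P\ra Q$. For a subspace $U\subseteq E$, let $M'\subseteq M$ be the sum of the images of its elements. Since $P$ is projective, $\Bcal(U)=\Hom_A(P,M')$. By semistability,
\[\dim\Bcal(U)\geq\dim\Hom_A(Q,M')\geq\dim U.\]
The invertible map provided by theorem \ref{ncrank} is $\Hom_A(\sigma,M)$ for some $\sigma:P^d\ra Q^d$.
\end{proof}

\begin{theorem}\label{stable}
Let $f:A\ra B$ be a ring epimorphism of finite dimensional $\Kbb$-algebras. The following are equivalent.
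\begin{enumerate}
\item $f$ is a universal localisation;
\item $\Tor_1^A(B,B)=0$ and there is a weight $\theta$ such that all simple $B$-modules are $\theta$-stable $A$-modules.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): By theorem \ref{Main}, $\Tor_1^A(B,B)=0$ and $B\cong A_{\{\sigma\}}$ for a single map $\sigma$. A simple $B$-module $S$ satisfies $\theta_\sigma(S)=0$. An $A$-submodule $0\neq U\neq S$ does not lie in $\Xcal_B$, so $\theta_\sigma(U)<0$ by (\ref{sub}).

(2) $\Rightarrow$ (1): The direct sum of the simple $B$-modules is $\theta$-semistable. Let $\sigma$ be the map obtained for it from lemma \ref{det}. Every $B$-module has a finite filtration with semisimple factors, so $\sigma\in\Sigma_f$. If $U$ is an $R$-submodule of a simple $B$-module, then $\Hom_A(\sigma,U)$ is bijective and hence $\theta(U)=0$. By stability, the simple $B$-modules remain simple over $R$.

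We claim that every $R$-submodule $U$ of a finite dimensional $B$-module $M$ is a $B$-submodule. If $U\neq0$, pick a simple $R$-submodule $U'\subseteq U$. A composition series of $M$ over $B$ is also one over $R$, so $U'$ is isomorphic to a simple $B$-module. Thus $U'$ lies in $\Xcal_B$ and is a $B$-submodule of $M$. The claim follows by induction on the dimension, applied to $U/U'\subseteq M/U'$.

In particular, $h(R)$ is a left ideal of $B$ containing $1$. So $h$ is surjective, $f$ is rational, and theorem \ref{Main} applies.
\end{proof}

\begin{remark}
The ring epimorphisms with $B$ finite dimensional and $\Tor_1^A(B,B)=0$ correspond to the functorially finite wide subcategories of finite dimensional $A$-modules (\cite{MS}, \S4). Theorem \ref{stable} says that such a subcategory comes from a universal localisation exactly when its simple objects are stable for a common weight. The subcategories covered by the sufficient condition of \cite{MS} were shown to be categories of semistable modules by Yurikusa (\cite{Y}).
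\end{remark}

\section{Recollements without compact objects}

A localising subcategory of $\Dcal(A)$ is \emph{smashing} if its inclusion has a right adjoint that preserves coproducts. The \emph{telescope conjecture} for $\Dcal(A)$ asserts that every smashing subcategory is generated by perfect complexes. For a homological ring epimorphism $f:A\ra B$, the kernel $\Scal_f$ of $B\otimes_A^\Lbb-$ is smashing, and $\Dcal(A)$ is a recollement of $\Dcal(B)$ and $\Scal_f$ (\cite{NS}, \S4). The cone of $f$ lies in $\Scal_f$, so $\Scal_f\neq0$ unless $f$ is an isomorphism. Theorem B of \cite{MV} gives conditions under which $\Scal_f$ is a derived module category. We now show that, for a finite dimensional algebra $A$, it may have no non-zero compact objects at all.

\begin{lemma}\label{count}
Let $A$ be a finite dimensional $\Kbb$-algebra with radical $J$, given by a quiver with relations on two vertices $0$ and $1$. Let $V$ be a finite dimensional module with $e_0V\neq0$. Suppose that $V$ has a submodule $U$ such that
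\[\dim e_i(U/JU)\ \geq\ \dim e_i(V/U)+\dim e_i(JU)\qquad(i=0,1),\]
with strict inequality for $i=1$. Then $\mathbb R\!\Hom_A(X,V)\neq0$ for every non-zero perfect complex $X$.
\end{lemma}

\begin{proof}
Represent $X$ by a minimal bounded complex in $A\mbox{-}proj$, and let $n_i$ be the total multiplicity of $P_i$ in its terms. For a finite dimensional module $M$, let $F(M)=\bigoplus_j\Hom_A(X^j,M)$, with the induced differential $d$. The functor $F$ is exact and
\[\dim F(M)=n_0\dim e_0M+n_1\dim e_1M.\]
By minimality, $d$ maps $F(M)$ into $F(JM)$. In particular it maps $F(U)$ into $F(JU)$, so its rank on $F(V)$ is at most $\dim F(V/U)+\dim F(JU)$.

Suppose that $F(V)$ is acyclic. Then its dimension is twice the rank of $d$. Comparing with the filtration $JU\subseteq U\subseteq V$, we get
\[\dim F(U/JU)\leq\dim F(V/U)+\dim F(JU).\]
The hypothesis forces $n_1=0$. All terms of $X$ are then sums of copies of $P_0$. The last non-zero term of $\Hom_A(X,V)$ is $(e_0V)^m$ for some $m\geq1$, and the image of $d$ in it is contained in $(e_0Je_0\cdot e_0V)^m$. This is a proper subspace, because $e_0Je_0$ is nilpotent. We have a contradiction.
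\end{proof}

\begin{theorem}\label{nocompact}
There are homological ring epimorphisms $f:A\ra B$ of $\Kbb$-algebras with
\begin{enumerate}
\item $\dim A=10$ and $B=M_7(\Kbb)$;
\item $\dim A=8$, $B=M_5(\Kbb\langle s,t\rangle)$ and $\pd_AB\leq1$,
\end{enumerate}
for which $\Scal_f$ is non-zero and contains no non-zero perfect complex. In both cases $f$ is not a universal localisation, and $\Scal_f$ is not equivalent to the derived category of any ring or dg algebra.
\end{theorem}

\begin{proof}
If $X$ lies in $\Scal_f$, then $\mathbb R\!\Hom_A(X,M)=0$ for every $B$-module $M$, by adjunction. In each case we use proposition \ref{construction} with $e=e_1$ and exhibit a $B$-module that satisfies the hypotheses of lemma \ref{count}.

(1) Let $H$ be given by an arrow $a:1\ra0$ and a loop $u$ at $0$, with relations $u^2=0=ua$. It has dimension $4$. Take $C=\Kbb$ and $Y=S_1$. This module is simple and injective, so $H\ra\End_\Kbb(Y)$ is a homological ring epimorphism by lemma \ref{test}. The injective $H$-module $I_0$ has a basis $p\in e_1I_0$ and $q,r\in e_0I_0$ with $ap=uq=r$, and its socle is $\Kbb r$. Hence $W=I_0\oplus I_0$ satisfies $\Ext_H^i(Y,W)=0$ for all $i\geq0$.

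We obtain an algebra $A$ of dimension $10$, a module $V$ of dimension $7$, and a homological ring epimorphism $A\ra\End_\Kbb(V)$. For the submodule $U=W$ of $V$ we have
\[V/U\cong S_1,\qquad U/JU\cong S_0^2\oplus S_1^2,\qquad JU\cong S_0^2,\]
so lemma \ref{count} applies.

(2) Let $H$ be the path algebra of the quiver with three arrows $x,y,z:1\ra0$, and let $C=\Kbb\langle s,t\rangle$. Let $Y$ be the representation with $e_1Y=e_0Y=C$ on which $x,y,z$ act by left multiplication with $1,s,t$. The representations on which $x$ is bijective are those of the form $Y\otimes_CM$. Thus $H\ra\End_C(Y)$ is the universal localisation at $x$. It is homological since $H$ is hereditary.

Let $W$ be the kernel of the surjection $I_0\ra I_1$ dual to left multiplication $x:e_1H\ra e_0H$. It has top $S_1^2$ and radical $S_0$. Applying $\Hom_H(Y,-)$ to this injective resolution of $W$ gives the dual of the bijection $x:e_1Y\ra e_0Y$. Hence $\Ext_H^i(Y,W)=0$ for all $i\geq0$.

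We obtain an algebra $A$ of dimension $5+3$, a bimodule $V$ of rank $5$ over $C$ with $\pd_AV\leq1$, and a homological ring epimorphism $A\ra\End_C(V)$. Consider the $B$-module $\overline V=V\otimes_C\Kbb$, where $s$ and $t$ act on $\Kbb$ as zero. It has the $A$-submodule $U=(e_0Y\otimes_C\Kbb)\oplus W\cong S_0\oplus W$, and
\[\overline V/U\cong S_1,\qquad U/JU\cong S_0\oplus S_1^2,\qquad JU\cong S_0.\]
Again lemma \ref{count} applies.

In both cases $f$ is not an isomorphism, so $\Scal_f\neq0$. A map in $\Sigma_f$ is a perfect complex lying in $\Scal_f$, so it is already invertible over $A$. Hence $R=A$ and $f$ is not a universal localisation. Finally, the inclusion of a smashing subcategory preserves compact objects. Thus $\Scal_f$ has no non-zero compact object, unlike any non-zero derived category of a dg algebra.
\end{proof}

\begin{remark}
Explicitly, the algebra in (1) arises from $H$ by adding loops $p_1,p_2$ at $1$ and arrows $q_1,q_2:1\ra0$, with relations $p_ip_j=q_ip_j=0$ and $ap_i=uq_i$. Here $V=P_1/\Kbb a$. The algebra in (2) arises from $H$ by adding loops $u,v$ at $1$, with relations $u^2=v^2=uv=vu=0$, $xu=xv=yv=zu=0$ and $yu=zv$.
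\end{remark}

These algebras have infinite global dimension. To reach global dimension two we use Auslander's technique of passing to the endomorphism ring of a generator (\cite{Au}).

\begin{theorem}\label{telescope}
There is a finite dimensional $\Kbb$-algebra $\Gamma$ of global dimension two such that $\Dcal(\Gamma)$ has a non-zero smashing subcategory containing no non-zero perfect complex.
\end{theorem}

\begin{proof}
Let $H$ and $f:A\ra B$ be as in theorem \ref{nocompact}(1), and put $N=W\otimes_\Kbb e_1H$, so that $H=A/N$. The algebra $H$ has radical square zero and its separated quiver is of type $A_3\sqcup A_1$. It is therefore representation finite, with indecomposable modules $S_0$, $S_1$, $He_0$, $He_1$ and $I_0$. Let $M$ be the direct sum of these five modules and $Ae_1$. Since $Ae_0=He_0$, the module $A$ is a direct summand of $M$.

We claim that $\add(M)$ is closed under submodules. Let $L\subseteq(Ae_1)^n\oplus Z$, where $Z$ is a finite dimensional $H$-module. If $L$ projects onto one of the copies of $Ae_1$, then this copy splits off and we use induction on $n$. Otherwise $L\subseteq(Je_1)^n\oplus Z$. Now $N^2=0$ and $e_1H\cdot\rad(H)=0$, so $NJ=0$. Hence $L$ is an $H$-module, which proves the claim.

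Put $\Gamma=\End_A(M)^{op}$. Every finite dimensional $\Gamma$-module is the cokernel of $\Hom_A(M,g)$ for some map $g$ in $\add(M)$. The kernel of $\Hom_A(M,g)$ is $\Hom_A(M,\ker(g))$, and this is projective by the claim. So $\Gamma$ has global dimension at most two.

Let $\varepsilon\in\Gamma$ be the idempotent belonging to the summand $A$ of $M$, so that $\varepsilon\Gamma\varepsilon\cong A$. The functor $j_!=\Gamma\varepsilon\otimes_A^\Lbb-:\Dcal(A)\ra\Dcal(\Gamma)$ is fully faithful, and its right adjoint $X\mapsto\varepsilon X$ preserves coproducts. Composing right adjoints, we see that the essential image of $\Scal_f$ under $j_!$ is a non-zero smashing subcategory of $\Dcal(\Gamma)$. If $j_!X$ is compact, then so is $X$, because $j_!$ is fully faithful and preserves coproducts. For $X$ in $\Scal_f$ this gives $X=0$, by theorem \ref{nocompact}.

The telescope conjecture holds for hereditary rings (\cite{KS}), so the global dimension of $\Gamma$ is exactly two.
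\end{proof}

\section{Examples}

The first two examples show that neither hypothesis in Theorem A of \cite{MV} can simply be dropped, even for algebras of global dimension two whose quiver has no oriented cycle. The third shows that corollary \ref{fg} needs its assumption on projective modules.

\begin{example}\label{gentle}
Let $A$ be the gentle algebra given by the quiver
\[\xymatrix{0\ar[r]^{\varepsilon}\ar@/_1.6pc/[rrr]_{\delta}&1\ar@<.5ex>[r]^{\alpha}\ar@<-.5ex>[r]_{\beta}&2\ar[r]^{\gamma}&3}\]
and the relations $\beta\varepsilon=0=\gamma\alpha$. (The part on the vertices $1,2,3$ is Asai's algebra from \cite{MS}, \S4.) Let $V$ have the basis $v_0,v_1,v_1',v_2,v_2',v_3$, where the index records the vertex, and put
\[\varepsilon v_0=v_1',\qquad\alpha v_1'=v_2',\qquad\beta v_1=v_2,\qquad\gamma v_2=\delta v_0=v_3.\]
All other products of an arrow and a basis vector are zero. The submodule $U=\langle v_1',v_2'\rangle$ has the resolution $0\ra P_2\ra P_1\ra U\ra0$. Since $\rad P_0\cong U\oplus P_3$, $\rad P_1\cong S_2\oplus P_2$ and $\rad P_2\cong P_3$, the global dimension of $A$ is two.

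The module $V$ is generated by $v_0$ and $v_1$, subject to $\alpha v_1=0$ and $\delta v_0=\gamma\beta v_1$. This gives the projective resolution
\[0\longrightarrow P_3\longrightarrow P_2\oplus P_3\longrightarrow P_0\oplus P_1\longrightarrow V\longrightarrow0.\]
Applying $\Hom_A(-,V)$ yields the complex
\[e_0V\oplus e_1V\xrightarrow{\ (m,n)\,\mapsto\,(\alpha n,\ \delta m-\gamma\beta n)\ }e_2V\oplus e_3V\xrightarrow{\ (m,n)\,\mapsto\,\gamma m\ }e_3V.\]
Its terms have dimensions $3,3,1$ and its maps have ranks $2$ and $1$. Hence $\End_A(V)=\Kbb$ and $\Ext_A^i(V,V)=0$ for $i>0$. By lemma \ref{test}, $f:A\ra\End_\Kbb(V)\cong M_6(\Kbb)$ is a homological ring epimorphism.

Now consider the submodule $U'=\langle v_0,v_1',v_2',v_3\rangle$. The modules $V/U'$ and $U$ have the same dimension vector, so $\theta(V)=\theta(U)+\theta(U')$ for every weight $\theta$. Thus $V$ is not stable for any weight. By theorem \ref{stable}, $f$ is not a universal localisation. In other words, the functorially finite wide subcategory $\add(V)$ is a counterexample to the conjecture in \cite{MS}, \S4.
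\end{example}

\begin{example}\label{pdone}
Let $H$ be the path algebra of the quiver with arrows $c:1\ra3$ and $x,y:2\ra3$, and let $C=\Kbb[t]$. Define $Y$ by $e_1Y=e_2Y=C$, $e_3Y=C^2$ and
\[c=\begin{pmatrix}1\\0\end{pmatrix},\qquad x=\begin{pmatrix}0\\1\end{pmatrix},\qquad y=\begin{pmatrix}1\\t\end{pmatrix}.\]
A representation $M$ has the form $Y\otimes_CM'$ if and only if the two maps
\[(c,x):e_1M\oplus e_2M\ra e_3M,\qquad(y,x):e_2M\oplus e_2M\ra e_3M\]
are bijective. So $H\ra\End_C(Y)$ is a universal localisation of a hereditary algebra, and it is homological.

Let $W$ be the kernel of the surjection $I_3\ra I_1\oplus I_2$ dual to $(c,x):e_1H\oplus e_2H\ra e_3H$. It has dimension vector $(0,1,1)$, and $x$ acts on it as zero. Since $(c,x)$ is bijective on $Y$, we have $\Ext_H^i(Y,W)=0$ for all $i\geq0$. We apply proposition \ref{construction} with $e=e_1$. The resulting algebra $A$ is obtained from $H$ by adding an arrow $b:1\ra2$ and the relation $xb=0$, and it has global dimension two. We get a homological ring epimorphism
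\[f:A\longrightarrow B=\End_C(V)\cong M_6(\Kbb[t])\qquad\text{with }\pd_AB\leq1.\]

The $B$-module $\overline V=V/Vt$ has dimension vector $(1,2,3)$ and contains $W$. Its $A$-submodule $U'$ generated by $e_1\overline V$ has dimension vector $(1,1,2)$. For $\sigma\in\Sigma_f$ we therefore have $\theta_\sigma(W)+\theta_\sigma(U')=\theta_\sigma(\overline V)=0$. By (\ref{sub}), both summands vanish and $\Hom_A(\sigma,W)$ is bijective. Thus $W$ lies in $\Xcal_R$. It does not lie in $\Xcal_B$, since it has dimension two. So $f$ is not a universal localisation.
\end{example}

\begin{example}\label{germs}
Let $\Lambda$ be the ring of continuous real functions on $[0,1]$, and let $\Lambda_t$ be the ring of germs at $t\in\{0,1\}$. Then $\Lambda_t$ is the localisation of $\Lambda$ at a maximal ideal. It is also the quotient of $\Lambda$ by the countably generated ideal of functions vanishing near $t$. Being flat and countably presented, it has projective dimension at most one (\cite{Je}). Write $T_2$ for upper triangular $2\times2$ matrices and consider
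\[f:A=T_2(\Lambda)\longrightarrow T_2(\Lambda_0)\times T_2(\Lambda_1)\longrightarrow B=M_2(\Lambda_0)\times T_2(\Lambda_1).\]
The first map is surjective and the second is a ring epimorphism. As a left $A$-module,
\[B\cong(Ae_{22}\otimes_\Lambda\Lambda_0)^2\oplus(A\otimes_\Lambda\Lambda_1).\]
Hence $B$ is finitely generated, flat and of projective dimension at most one. In particular, $f$ is homological.

Let $S_{i,t}$ be the one-dimensional $A$-module given by evaluating the $i$-th diagonal entry at $t$. For $P$ in $A\mbox{-}proj$, the dimension of $\Hom_A(P,S_{i,t})$ is the rank at $t$ of a finitely generated projective $\Lambda$-module. It does not depend on $t$, since $[0,1]$ is connected. Let $\sigma:P\ra Q$ be in $\Sigma_f$. As $S_{1,1}$ is a $B$-module, the spaces $\Hom_A(P,S_{1,0})$ and $\Hom_A(Q,S_{1,0})$ have the same dimension. Moreover, $S_{1,0}$ is an $A$-submodule of the simple $B$-module $\mathbb R^2$ given by evaluation at $0$. So $\Hom_A(\sigma,S_{1,0})$ is injective, and hence bijective. Thus $S_{1,0}$ lies in $\Xcal_R$ but not in $\Xcal_B$, and $f$ is not a universal localisation.
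\end{example}

\end{document}
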